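\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}

\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\numberwithin{definition}{section}
\numberwithin{assumption}{section}
\numberwithin{lemma}{section}
\numberwithin{proposition}{section}

\begin{document}
\title[Private retrieval with sublinear extra storage]{Single-server private information retrieval with sublinear extra storage}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Private information retrieval allows a client to read one bit of an $n$-bit database without telling the server which one.
Beimel, Ishai and Malkin showed in 2000 that a server keeping $r$ extra bits beside the database must spend time $\Omega(n/r)$ on a query.
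In 2023, Lin, Mook and Wichs obtained time $n^{o(1)}$ with a single server from the ring learning with errors assumption, but their server stores tables which exceed the database by an unbounded factor.
We show that $o(n)$ extra bits are enough.
Under ring learning with errors with subexponential modulus, our server stores the database unchanged, together with $n/2^{\sqrt{\log n}}$ further bits, and answers in time $2^{O((\log n\log\log n)^{3/4})}$, up to a polynomial in the security parameter.
The product of extra storage and time thus meets the lower bound up to a factor $n^{o(1)}$.
\end{abstract}

\section*{Notations}
All logarithms are to base $2$.
The letter $n$ denotes the length of the database and is assumed to be sufficiently large.
We put $\Lambda=\log n$ and $[d]=\{0,1,\dots,d-1\}$.
For a commutative ring $K$ and a finite set $\Omega$, the elements of $K^\Omega$ are column vectors and $I_\Omega$ is the identity matrix.
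A matrix is called \emph{simple} if each of its rows has at most one non-zero entry.
For a polynomial $g$ with integer coefficients, $\|g\|$ is the sum of the absolute values of the coefficients.
Time is measured on a random access machine.
We shall use the classical estimates
\begin{equation}\label{cheb}
2^y\leq\prod_{p\leq y}p\leq4^y,\qquad\#\{p\leq y\}=O(y/\log y),
\end{equation}
where $p$ runs over the primes and $y$ is large.

\section{Introduction}
\label{intro}
We begin with the model, which is due to Beimel, Ishai and Malkin \cite{BIM}, and with the assumption on which privacy will rest.

\begin{definition}
\label{defpir}
A single-server private information retrieval (PIR) scheme with $r$ extra bits works as follows.
A deterministic algorithm computes from a database $x\in\{0,1\}^n$ a string of $r$ bits, and the server stores $x$ and this string.
A client with a position $i$ and a security parameter $\lambda$ sends one randomized query.
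The server returns an answer without changing what it stores, and from the answer the client always recovers $x_i$.
For $n\leq\poly(\lambda)$, the queries for any two positions are required to be computationally indistinguishable.
\end{definition}

There is no key in this model, and a client keeps nothing from one query to the next.
The same stored data therefore serves any number of clients.
With a single server, sublinear communication is impossible without a computational assumption \cite{CGKS}.
Ours is the ring learning with errors assumption of Lyubashevsky, Peikert and Regev \cite{LPR}, with a subexponential ratio of modulus to noise.
For a power of two $\nu$, put $R_\nu=\ZZ[Z]/(Z^\nu+1)$ and define $\|\cdot\|$ on $R_\nu$ by means of the representatives of degree less than $\nu$.

\begin{assumption}
\label{rlwe}
There are constants $c,c'>0$ with the following property.
For every power of two $\nu$ there are a prime $M\geq2^{\nu^c}$ and a distribution $\chi$ on $\{e\in R_\nu\,|\,\|e\|\leq\nu^{c'}\}$, which can be generated and sampled in time $\poly(\nu)$, such that polynomially many pairs
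\[
(a_k,\ a_ks+e_k)\in(R_\nu/MR_\nu)^2
\]
are computationally indistinguishable from uniform pairs.
Here $s$ and the $a_k$ are uniform, the $e_k$ are drawn from $\chi$, and all of them are independent.
\end{assumption}

Our main result is the following.

\begin{theorem}
\label{main}
Under Assumption \ref{rlwe}, there is a single-server PIR scheme with at most $n\cdot2^{-\sqrt{\log n\log\log n}}$ extra bits in which the server answers a query in time
\[
2^{O((\log n\log\log n)^{3/4})}\cdot\poly(\lambda).
\]
The communication and the time of the client are $2^{O(\sqrt{\log n\log\log n})}\poly(\lambda)$.
The extra bits do not depend on $\lambda$ and are computed in time $n^{1+o(1)}$.
\end{theorem}

It is one case of a trade-off.
We call a pair $(L,a)$, consisting of an integer and a real number, \emph{admissible} if
\begin{equation}\label{adm}
\log\Lambda\leq L\leq\sqrt{\Lambda\log\Lambda},\qquad\frac{\Lambda\log\Lambda}{L}\leq a\leq\Lambda.
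\end{equation}

\begin{theorem}
\label{tradeoff}
Let $(L,a)$ be admissible.
Under Assumption \ref{rlwe}, there is a single-server PIR scheme with at most $n2^{-a}$ extra bits and server time
\[
2^{O(\sqrt{a\Lambda\log L})}\cdot\poly(\lambda).
\]
The communication and the time of the client are $\poly(\lambda,2^L)$.
The extra bits do not depend on $\lambda$ and are computed in time $n\cdot2^{O(\Lambda\log\Lambda/L)}$.
\end{theorem}

For instance, $L=\lceil(\log\Lambda)^2\rceil$ and $a=\Lambda/\log\Lambda$ give $n^{1-1/\log\log n}$ extra bits, server time $n^{o(1)}$ and communication $(\log n)^{O(\log\log n)}$, if factors $\poly(\lambda)$ are ignored.
\par
Beimel, Ishai and Malkin \cite{BIM} proved that the server time $T$ satisfies $rT=\Omega(n)$, and Persiano and Yeo \cite{PY} gained a logarithmic factor for a single server.
The closest construction is that of Lin, Mook and Wichs \cite{LMW}, which is also based on ring learning with errors.
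It has storage $n^{1+\varepsilon}$ and polylogarithmic time, or storage $n^{1+o(1)}$ and time $n^{o(1)}$.
In both cases the storage is superlinear.
Earlier proposals \cite{BIPW,CHR} need a key.
For a constant number of non-colluding servers, Henzinger and Ragavan \cite{HR} recently found information-theoretic schemes in which each server stores its own encoding of $n+1$ bits.
Their time is $n^{0.82}$ for two servers and stays above $n^{1/2}$ for any number of servers.
They point out how far the earlier schemes are from the lower bound.
\par
To our knowledge, no single-server scheme was known with storage $O(n)$ and time $n^{1-\varepsilon}$.
Theorem \ref{main} gives storage $n+o(n)$, time $n^{o(1)}$ and $rT=n^{1+o(1)}$.
We do not reach polylogarithmic time, and we do not decide whether the lower bound can be met when $r=n^\alpha$ for a fixed $0<\alpha<1$.
\par
The protocol follows \cite{LMW}.
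The client encrypts its position with the scheme of Brakerski and Vaikuntanathan \cite{BV}, and the server evaluates a polynomial at the ciphertexts by the Chinese remainder method of Kedlaya and Umans \cite{KU}.
That method looks up values in large tables.
We arrange that every table is a convolution of the database, and then recompute an entry when it is needed.
\par
For this we use ideas from the study of matrix rigidity.
Discarding indices of untypical weight goes back to Alman and Williams \cite{AW}.
Dvir and Liu \cite{DL} treated convolutions through Fourier transforms with many prime factors, and Alman \cite{Alman} and Kivva \cite{Kivva} split Kronecker products into sparse factors.
Those works write a matrix as a sparse matrix plus a matrix of smaller rank.
This alone is not enough here, because the rank is still $n^{1-o(1)}$ and the server cannot read that many values (compare \cite{DGW}).
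Lemma \ref{key} shows that the part of smaller rank can be stored in such a way that it, too, is read only at a few places.
\par
The paper is arranged as follows.
Section \ref{indexes} defines the indexes of a matrix, and Section \ref{keysection} contains the key lemma.
In Section \ref{convolutions} we apply it to convolutions.
Section \ref{polynomial} attaches a polynomial to the database and shows how to evaluate it.
Up to that point no assumption is used.
The protocol and the proofs of the two theorems are given in Section \ref{protocol}.

\section{Indexes of a matrix}
\label{indexes}
In this section and the next, $K$ is a commutative ring.

\begin{definition}
Let $A:K^\Omega\rightarrow K^{\Omega'}$ be a linear map and $t\geq1$.
An index for $A$ of size $r$ and width $t$ consists of a matrix $E$ with at most $r$ rows and a matrix $S$ with at most $t$ non-zero entries in each row, such that
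\[
Ax=S\begin{pmatrix}x\\Ex\end{pmatrix}\qquad(x\in K^\Omega).
\]
\end{definition}

Once $Ex$ has been stored, any entry of $Ax$ is thus a linear combination of at most $t$ entries of $x$ and $Ex$.
A simple matrix has an index of size $0$ and width $1$.
Permutations, diagonal matrices, restriction to a subset and extension by zero are simple, and so are Kronecker products of simple matrices.

\begin{lemma}
\label{compose}
If $A_1$ and $A_2$ have indexes of sizes $r_1,r_2$ and widths $t_1,t_2$, then $A_2A_1$ has an index of size $r_1+r_2$ and width $t_1t_2$.
\end{lemma}
\begin{proof}
Store $E_1x$ and $E_2A_1x$.
An entry of $A_2A_1x$ is a combination of at most $t_2$ entries of $A_1x$ and $E_2A_1x$.
Each of these is either stored or a combination of at most $t_1$ entries of $x$ and $E_1x$.
\end{proof}

Note that the intermediate vector $A_1x$ is not stored.

\section{A key lemma}
\label{keysection}
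Let $X$ be a finite set.
We write an element of $K^{X\times\{0,1\}}$ as a pair $(v_0,v_1)$ of elements of $K^X$.
For an endomorphism $T$ of $K^X$, define
\[
\mathbf{l}(T)(v_0,v_1)=(v_0,\ v_1+Tv_0),\qquad\mathbf{u}(T)(v_0,v_1)=(v_0+Tv_1,\ v_1).
\]
Now let $X_1,\dots,X_\ell$ be sets with at most $Q$ elements each, let $\Omega_0$ be any finite set, and put
\[
\Omega=\prod_{i=1}^\ell(X_i\times\{0,1\})\times\Omega_0.
\]
By a \emph{layer} on $\Omega$ we mean a matrix of one of the forms
\[
\mathbf{l}(T_1)\otimes\cdots\otimes\mathbf{l}(T_\ell)\otimes I_{\Omega_0},\qquad
\mathbf{u}(T_1)\otimes\cdots\otimes\mathbf{u}(T_\ell)\otimes I_{\Omega_0},
\]
where $T_i$ is an arbitrary endomorphism of $K^{X_i}$.

\begin{lemma}
\label{key}
Suppose that $\ell!$ is invertible in $K$, and let $w$ be an integer with $1\leq w\leq\ell/2$.
Then every layer on $\Omega$ has an index of size
\[
(\ell+2)\,|\Omega|\exp(-2w^2/\ell)
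\]
and width $(2\ell Q/w)^{2w}$.
\end{lemma}
\begin{proof}
Exchanging $0$ and $1$ interchanges the two kinds of layers, so we may assume that our layer $U$ is of the first kind.
The \emph{level} of a point of $\Omega$ is the number of ones among its $\ell$ bits.
For $x\in K^\Omega$, let $x^{(h)}$ be the vector which agrees with $x$ on level $h$ and vanishes elsewhere.
\par
Write $U=(1+N_1)\cdots(1+N_\ell)$, where $N_i$ acts on the $i$-th factor by $(v_0,v_1)\mapsto(0,T_iv_0)$ and as the identity on the other factors.
The $N_i$ commute and satisfy $N_i^2=0$.
Put
\[
\sigma_j=\sum_{|J|=j}\ \prod_{i\in J}N_i,
\]
where $J$ runs over subsets of $\{1,\dots,\ell\}$.
Then $U=\sum_j\sigma_j$.
The matrix $\sigma_j$ sends vectors supported on level $h$ to vectors supported on level $h+j$, and each of its rows has at most $\binom{\ell}{j}Q^j$ non-zero entries.
In the product $\sigma_u\sigma_{j-u}$ only the pairs of disjoint subsets survive, so
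\begin{equation}\label{divided}
\sigma_u\sigma_{j-u}=\binom{j}{u}\sigma_j\qquad(0\leq u\leq j\leq\ell).
\end{equation}
\par
Put $h_0=\lfloor\ell/2-w\rfloor\geq0$.
Call a level $h$ low if $h\leq h_0$, high if $h\geq\ell/2+w$, and middle otherwise.
The level of a uniform point of $\Omega$ is a sum of $\ell$ independent uniform bits.
By Hoeffding's inequality, the low levels together contain at most $|\Omega|\exp(-2w^2/\ell)$ points, and so do the high levels.
We store all entries of $Ux$ on the low and the high levels.
\par
Let $h$ be a middle level and put $u=h-h_0$.
Then $1\leq u\leq2w$.
Define
\[
z_h=\sum_{j=u}^{h}\binom{j}{u}^{-1}\sigma_{j-u}\,x^{(h-j)}.
\]
The binomial coefficients divide $\ell!$, so they are invertible.
Every term is supported on the level $(h-j)+(j-u)=h_0$, which is low.
We store the entries of $z_h$ on that level.
There are at most $2w\leq\ell$ middle levels, so the number of stored entries is at most the asserted size.
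\par
By (\ref{divided}) we have
\begin{equation}\label{recover}
(Ux)^{(h)}=\sum_{j=0}^h\sigma_jx^{(h-j)}=\sum_{j=0}^{u-1}\sigma_jx^{(h-j)}+\sigma_uz_h.
\end{equation}
Hence an entry of $Ux$ on a middle level is a combination of at most
\[
\sum_{j=0}^{2w}\binom{\ell}{j}Q^j\leq\left(\frac{\mathrm{e}\ell}{2w}\right)^{2w}Q^{2w}\leq\left(\frac{2\ell Q}{w}\right)^{2w}
\]
entries of $x$ and $z_h$.
The other entries of $Ux$ are stored.
\end{proof}

\section{Convolutions}
\label{convolutions}
Let $H=\prod_{i=1}^\ell\ZZ/q_i\ZZ$, where $q_1,\dots,q_\ell$ are primes not exceeding $Q$, repetitions being allowed.
Put $G=H\times H$ and let $N$ be the exponent of $H$.
We fix a prime $p>\max(\ell,Q)$ and put
\[
K=\FF_p[\zeta]/(\Phi_N(\zeta)),
\]
where $\Phi_N$ is the cyclotomic polynomial.
This ring is a product of fields, in each of which $\zeta$ has order $N$.
The integers $\ell!$ and $N$ are invertible in $K$.
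\par
For a prime $q$ dividing $N$, let $F_q=(\zeta^{yzN/q})_{y,z\in\ZZ/q\ZZ}$ be the Fourier matrix.
It satisfies $F_q^{-1}=q^{-1}\iota F_q$, where $(\iota v)(z)=v(-z)$.
We put $F_H=\bigotimes_iF_{q_i}$ and $F_G=F_H\otimes F_H$.
\par
The next lemma turns $F_q$ into block triangular matrices by Whitehead's identity.
It needs one auxiliary bit, whose value may be arbitrary.

\begin{lemma}
\label{whitehead}
There is a simple matrix $\mu_q$ such that
\[
F_q\otimes I_{\{0,1\}}=\mu_q\,\mathbf{l}(F_q)\,\mathbf{u}(-F_q^{-1})\,\mathbf{l}(F_q).
\]
\end{lemma}
\begin{proof}
The three triangular factors act in turn by
\begin{align*}
(v_0,v_1)&\mapsto(v_0,\ v_1+F_qv_0)\\
&\mapsto(-F_q^{-1}v_1,\ v_1+F_qv_0)\\
&\mapsto(-F_q^{-1}v_1,\ F_qv_0).
\end{align*}
The map $\mu_q(y_0,y_1)=(y_1,-q\,\iota y_0)$ sends the last pair to $(F_qv_0,F_qv_1)$.
\end{proof}

Adjoining $\ell$ new bits would enlarge our vectors by a factor $2^\ell$, which is more than Lemma \ref{key} can save.
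So we borrow the bits from the half of $G$ which is not being transformed.
Borrowed bits are a familiar device in reversible and quantum circuits \cite{Barenco}.

\begin{proposition}
\label{conv}
Let $\kappa\in K^G$ and let $w$ be an integer with $1\leq w\leq\ell/2$.
The convolution $x\mapsto\kappa\ast x$ on $K^G$ has an index of size
\[
24(\ell+2)\,|G|\exp(-2w^2/\ell)
\]
and width $t=(2\ell Q/w)^{24w}$.
\end{proposition}
\begin{proof}
Take a set $\Omega_0$ with $\lceil|H|/2^\ell\rceil$ elements.
By numbering its elements, we embed the second factor $H$ of $G$ into $\{0,1\}^\ell\times\Omega_0$.
This embeds $G$ into
\[
\Omega=H\times\{0,1\}^\ell\times\Omega_0=\prod_{i=1}^\ell(\ZZ/q_i\ZZ\times\{0,1\})\times\Omega_0.
\]
Since $|H|\geq2^\ell$, we have $|\Omega|\leq2|G|$.
\par
To apply $F_H\otimes I_H$, we may extend a vector by zero from $G$ to $\Omega$, apply
\[
\bigotimes_{i=1}^\ell(F_{q_i}\otimes I_{\{0,1\}})\otimes I_{\Omega_0},
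\]
and restrict to $G$.
By Lemma \ref{whitehead}, the displayed matrix is the product of a simple matrix and three layers.
The same argument applies to $I_H\otimes F_H$.
So $F_G$ is a product of six layers and some simple matrices, and the same is true of $F_G^{-1}=|G|^{-1}\iota F_G$.
Finally,
\[
\kappa\ast x=F_G^{-1}\,\mathrm{diag}(F_G\kappa)\,F_Gx.
\]
The convolution is therefore a product of twelve layers and some simple matrices.
The proposition follows from Lemma \ref{key} and Lemma \ref{compose}.
\end{proof}

We also need to know that this index can be built and used quickly.

\begin{lemma}
\label{effective}
Let $\tau\geq\max(\ell,N,p)$, and suppose that any entry of $F_G\kappa$ can be computed in time $\poly(\tau)$.
Then the stored vector of Proposition \ref{conv} can be computed from $x$ in time $|G|\poly(\tau)$.
Given random access to it and to $x$, any entry of $\kappa\ast x$ can be computed in time $t\cdot\poly(\tau)$.
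\end{lemma}
\begin{proof}
Arithmetic in $K$, the embedding of $G$ into $\Omega$, and finding the non-zero entry in a row of any of our simple matrices take time $\poly(\tau)$.
\par
To build the index, we apply the factors one after another.
For a layer with input $v$, all the vectors $\sigma_jv$ are the coefficients of $\prod_i(1+\xi N_i)v$, where $\xi$ is an indeterminate.
Applying the $\ell$ factors in turn costs $O(\ell^2Q|\Omega|)$ operations in $K$.
From these vectors we obtain the output of the layer and the vectors $z_h$ with $O(\ell^2|\Omega|)$ further operations.
\par
The entries belonging to one level are written consecutively, without gaps.
The address of an entry can be found in time $\poly(\tau)$, because the lexicographic rank of a bit string among the strings of the same weight is a sum of at most $\ell$ binomial coefficients.
\par
A term in a row of (\ref{recover}) is given by a set $J$ of positions at which the row has bit $1$, together with an element of $\ZZ/q_i\ZZ$ for each $i\in J$.
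Its coefficient is a product of entries of the $T_i$.
So the terms can be listed in time $\poly(\tau)$ each.
The recursion in Lemma \ref{compose} has bounded depth, and it visits $O(t)$ terms in all.
\end{proof}

\section{The polynomial attached to a database}
\label{polynomial}
From now on $(L,a)$ is a fixed admissible pair.
Put
\[
d=2^L,\qquad b=\Lambda\log\Lambda/L,
\]
and let $m$ be the least even integer with $d^m\geq n$.
By (\ref{adm}) we have
\begin{equation}\label{params}
L\leq b\leq a,\qquad m\leq\Lambda/L+2\leq\Lambda\leq d,\qquad d^m\leq nd^2.
\end{equation}
We write positions in base $d$ and regard the database as a family $(x_j)_{j\in[d]^m}$.
The additional entries are zero and are not stored.
Define
\[
D(X)=\prod_{k=1}^{d-1}(X-k)(X+k)
\]
and
\[
f(X_1,\dots,X_m)=\sum_{j\in[d]^m}x_j\prod_{k=1}^mD(X_k-j_k)\in\ZZ[X_1,\dots,X_m].
\]
As $D$ vanishes at all non-zero differences of elements of $[d]$, we have
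\begin{equation}\label{interp}
f(i)=D(0)^mx_i\quad(i\in[d]^m),\qquad D(0)=\pm((d-1)!)^2.
\end{equation}
The norm $\|\cdot\|$ is submultiplicative on $\ZZ$, on $\ZZ[Y,Z]$ and on $R_\nu$.
If $y_1,\dots,y_m$ lie in one of these rings and $\|y_k\|\leq V$ for all $k$, it follows that
\begin{equation}\label{size}
\|f(y)\|\leq d^m(V+2d)^{(2d-2)m}\leq(V+2d)^{2dm}.
\end{equation}
\par
We first evaluate $f$ modulo small primes.
Put $P=d\lceil\Lambda^3\rceil$.

\begin{proposition}
\label{modp}
There is a string of at most $n2^{-a}$ bits, computable from $x$ in time $n2^{O(b)}$, with the following property.
Given random access to $x$ and to this string, one can compute $f(y)$ modulo $p$ in time $2^{O(\sqrt{a\Lambda\log L})}$ for every prime $p$ with $d<p\leq P$ and every $y\in[p]^m$.
\end{proposition}
\begin{proof}
Let $Q$ be the least prime for which the product $N$ of all primes up to $Q$ is at least $2P$.
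Then $N/Q<2P=2^{O(L)}$.
By (\ref{cheb}) we get $Q=O(L)$, and $N$ has $O(L/\log L)$ prime factors.
Moreover, $N<2PQ\leq d\Lambda^{O(1)}$.
\par
Put $H=(\ZZ/N\ZZ)^{m/2}$ and $G=H\times H$.
By (\ref{params}),
\[
n\leq|G|\leq d^m\Lambda^{O(m)}\leq n2^{O(b)}.
\]
By the Chinese remainder theorem, $H$ is a product of $\ell$ cyclic groups of prime order at most $Q$, where $\ell=O(\Lambda/\log L)$.
Since $Q^{2\ell}\geq|G|\geq n$, we actually have
\begin{equation}\label{ell}
\ell=\Theta(\Lambda/\log L).
\end{equation}
In particular $\ell\leq\Lambda$, and every prime $p>d$ exceeds $\ell$ and $Q$.
\par
Fix a prime $p$ with $d<p\leq P$ and let $K$ be as in Section \ref{convolutions}.
Define $\kappa_0:\ZZ/N\ZZ\rightarrow\FF_p\subset K$ by $\kappa_0(z)=D(z)$ for the representatives $-d<z\leq N-d$, and put
\[
\kappa(z_1,\dots,z_m)=\prod_{k=1}^m\kappa_0(z_k).
\]
Extend $x$ by zero from $[d]^m$ to $G$.
If $y\in[p]^m$ and $j\in[d]^m$, then $-d<y_k-j_k<P\leq N-d$.
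Therefore
\[
(\kappa\ast x)(y)=f(y)\bmod p.
\]
An entry of $F_G\kappa$ is a product of $m$ sums of $N$ terms.
So Lemma \ref{effective} applies with $\tau=2^{O(L)}$.
\par
Put $w=\lceil C\sqrt{a\ell}\,\rceil$, where $C\geq1$ is an absolute constant chosen below.
Suppose first that $w\leq\ell/2$.
For each $p$ we store the vector given by Proposition \ref{conv}, using the same number of bits for every entry and every $p$.
There are $2^{O(L)}$ primes, and $2^{O(L)}$ bits suffice for an entry.
So the total number of bits is at most
\[
2^{O(L)}|G|\exp(-2w^2/\ell)\leq n2^{O(b)}\exp(-2C^2a).
\]
Since $b\leq a$, this is at most $n2^{-a}$ if $C$ is large enough.
The time for computing the string is $|G|2^{O(L)}=n2^{O(b)}$.
\par
Next, $\ell/w\leq\sqrt{\ell/a}\leq\sqrt{\Lambda/b}\leq\sqrt{L}$.
By (\ref{ell}), the width $t$ satisfies
\[
\log t=24w\log(2\ell Q/w)=O(\sqrt{a\ell}\,\log L)=O(\sqrt{a\Lambda\log L}).
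\]
One value takes time $t\cdot2^{O(L)}$.
This is within the asserted bound, because $L\leq\sqrt{a\Lambda}$.
\par
If $w>\ell/2$, then $a=\Omega(\ell)$, and (\ref{ell}) gives $\sqrt{a\Lambda\log L}=\Omega(\Lambda)$.
In this case we store nothing and evaluate $f$ from its definition in time $2^{O(\Lambda)}$.
\end{proof}

Two rounds of Chinese remaindering, as in \cite{KU}, now give the values of $f$ at arbitrary integers.

\begin{proposition}
\label{integer}
Given random access to $x$ and to the string of Proposition \ref{modp}, one can compute the integer $f(y)$ in time
\[
2^{O(\sqrt{a\Lambda\log L})}\cdot\poly(B)
\]
for every $B\geq1$ and every $y\in\ZZ^m$ with $|y_k|\leq2^B$ for all $k$.
\end{proposition}
\begin{proof}
Suppose first that $0\leq y_k\leq n^2$ for all $k$.
By (\ref{size}),
\[
|f(y)|\leq(2n^2)^{2dm}\leq2^{6d\Lambda^2}.
\]
By (\ref{cheb}), the product of the primes $p$ with $d<p\leq P$ is at least $2^{P-2d}$, which exceeds $2|f(y)|$.
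So $f(y)$ is determined by its residues modulo these primes.
We obtain each residue by applying Proposition \ref{modp} to $y\bmod p$.
\par
Now let $y$ be arbitrary.
If $B>n$, we evaluate $f$ from its definition in time $\poly(B)$.
Otherwise put $P'=2dm(B+L+2)+2$.
Then $P'\leq n^2$, because $d=n^{o(1)}$.
By (\ref{size}) we have $|f(y)|\leq2^{P'-2}$, so $f(y)$ is determined by its residues modulo the primes $p'\leq P'$.
For each such prime, take $y'\in[p']^m$ congruent to $y$, compute the integer $f(y')$ by the first case, and reduce it modulo $p'$.
\par
Altogether we use Proposition \ref{modp} at most $PP'$ times.
This number and the time for the remaining arithmetic are $\poly(d,B)$.
\end{proof}

\section{The retrieval protocol}
\label{protocol}
We keep the notations of the last section and let $c,c'$ be as in Assumption \ref{rlwe}.
Let $\nu$ be the least power of two such that
\[
\nu\geq\lambda\qquad\mbox{and}\qquad\nu^c>1+2dm\log(5d\nu^{c'}).
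\]
Then $\nu\leq\poly(\lambda,d)$.
Let $M$ and $\chi$ be the modulus and the distribution belonging to $\nu$, and write $R=R_\nu$.
We have $\log M\leq\poly(\nu)$ and
\begin{equation}\label{modulus}
M>2(5d\nu^{c'})^{2dm}.
\end{equation}
Fix a prime $\pi$ with $d<\pi\leq2d$.
It divides neither $M$ nor $D(0)$.
\par
The server stores $x$ and the string of Proposition \ref{modp}.
To read the position $i=(i_1,\dots,i_m)\in[d]^m$, the two parties proceed as follows.
\begin{enumerate}
\item The client draws $s,\alpha_1,\dots,\alpha_m$ uniformly from $R/MR$ and $e_1,\dots,e_m$ from $\chi$.
It sends $\nu$, $M$ and the pairs $(\alpha_k,\beta_k)$, where
\[
\beta_k=\alpha_ks+\pi e_k+i_k\in R/MR.
\]
\item The server lifts $\alpha_k$ and $\beta_k$ to polynomials in $Z$ of degree less than $\nu$ with coefficients in $[M]$.
It returns the polynomial
\[
g(Y,Z)=f(\beta_1-\alpha_1Y,\dots,\beta_m-\alpha_mY)\in\ZZ[Y,Z].
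\]
\item The client computes $g(s,Z)$ in $R/MR$ and lifts it to the element of $R$ with coefficients in $(-M/2,M/2)$.
It outputs $0$ if this element is divisible by $\pi$, and $1$ otherwise.
\end{enumerate}

\begin{proposition}
\label{correct}
The client always outputs $x_i$.
Under Assumption \ref{rlwe}, the queries for any two positions are computationally indistinguishable when $n\leq\poly(\lambda)$.
\end{proposition}
\begin{proof}
Put $v=f(i_1+\pi e_1,\dots,i_m+\pi e_m)\in R$.
Then $g(s,Z)\equiv v$ modulo $M$.
Since $\|i_k+\pi e_k\|\leq3d\nu^{c'}$, the inequalities (\ref{size}) and (\ref{modulus}) give $\|v\|<M/2$.
So the lift computed by the client is $v$.
By (\ref{interp}) we have $v\equiv D(0)^mx_i$ modulo $\pi$, and this vanishes exactly when $x_i=0$.
\par
Because $\pi$ is invertible modulo $M$, the map $(\alpha,\beta)\mapsto(\pi\alpha,\pi\beta+i_k)$ is a bijection of $(R/MR)^2$.
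Applied to the $k$-th of $m$ pairs for each $k$, it sends uniform pairs to uniform pairs, and it sends the pairs of Assumption \ref{rlwe} to a query for $i$.
As $\lambda\leq\nu\leq\poly(\lambda)$, a query for any position is indistinguishable from a uniform one.
\end{proof}

\begin{proposition}
\label{time}
The server can compute $g$ in time $2^{O(\sqrt{a\Lambda\log L})}\poly(\lambda)$.
The communication and the time of the client are $\poly(\lambda,d)$.
\end{proposition}
\begin{proof}
The polynomial $g$ has degree less than $2dm$ in $Y$ and less than $\Delta=2dm\nu$ in $Z$.
By (\ref{size}), $\|g\|\leq(2\nu M+2d)^{2dm}$.
So $g$ can be written with $\poly(\lambda,d)$ bits, which proves the second assertion.
\par
Let $W$ be the least power of two exceeding $2(2\nu M+2d)^{2dm}$.
The substitution $Z=W$, $Y=W^\Delta$ turns $\beta_k-\alpha_kY$ into an integer $y_k$ of $\poly(\lambda,d)$ bits, and
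\[
g(W^\Delta,W)=f(y_1,\dots,y_m).
\]
The server computes the right-hand side by Proposition \ref{integer}.
Distinct monomials of $g$ become distinct powers of $W$, and every coefficient lies in $(-W/2,W/2)$.
So the coefficients of $g$ are the balanced digits of this integer in base $W$.
The factor $\poly(d)=2^{O(L)}$ is absorbed in $2^{O(\sqrt{a\Lambda\log L})}$.
\end{proof}

We can now prove the two theorems.

\begin{proof}[Proof of Theorem \ref{tradeoff}]
By Proposition \ref{correct}, the protocol is a PIR scheme in the sense of Definition \ref{defpir}.
Its extra bits are those of Proposition \ref{modp}, and they do not involve $\lambda$.
The remaining bounds are given by Proposition \ref{time}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $L=\lfloor\sqrt{\Lambda\log\Lambda}\rfloor$ and $a=\Lambda\log\Lambda/L$.
This pair is admissible, and
\[
\sqrt{\Lambda\log\Lambda}\leq a\leq2\sqrt{\Lambda\log\Lambda}.
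\]
Hence $\sqrt{a\Lambda\log L}=O((\Lambda\log\Lambda)^{3/4})$, and Theorem \ref{tradeoff} gives all the assertions.
\end{proof}

\end{document}
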